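\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\vp{\varepsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\m{\mathfrak{m}}
\def\w{\mathsf{w}}
\def\f{\mathsf{f}}
\def\dg{d^\dagger_{\mathrm{gr}}}
\def\df{d^\dagger_{\mathrm{fpp}}}

\title{Scaling limit of random planar maps with high degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the duals of critical non-generic Boltzmann planar maps of type $a\in(3/2,5/2)$ with a large perimeter. Kammerer found the scaling limit of their tree of first passage percolation geodesics to the root, and conjectured that adding shortcuts to this tree gives the scaling limit of the distance itself. We prove this conjecture for every $a$. In the dilute case $a\in(2,5/2)$, we also show that the dual graph distance is asymptotically an explicit multiple of the first passage percolation distance, and that the map converges for both distances in the Gromov--Hausdorff sense, without extraction of a subsequence. Our main tool is a peeling exploration in which some edges are frozen.
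\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Boltzmann maps and their dual distances}

This paper deals with the metric geometry of large planar maps having vertices of high degree. They are obtained by duality from the maps with large faces of \cite{LGM11}.

All our maps are planar, bipartite and rooted, and $f_r$ stands for the root face. The \emph{size} of a face is $|f|=\deg(f)/2$. Given non-negative numbers ${\bf q}=(q_k)_{k\ge1}$, a map receives the weight $\prod_{f\neq f_r}q_{|f|}$. Let $W^{(\ell)}$ be the total weight of the maps with $|f_r|=\ell$, with $W^{(0)}=1$, and let $\P^{(\ell)}$ be the corresponding probability measure. \textbf{Throughout, $\bf q$ is critical non-generic of type $a\in(3/2,5/2)$}, which means that for some $p_{\bf q},c_{\bf q}>0$,
$$
W^{(\ell)}\sim\frac{p_{\bf q}}2\,c_{\bf q}^{\ell+1}\ell^{-a}\qquad\text{as }\ell\to\infty.
$$
With $\bf q$ comes the probability measure $\nu$ on $\Z$ given by $\nu(k)=q_{k+1}c_{\bf q}^k$ for $k\ge0$ and $\nu(-k)=2W^{(k-1)}c_{\bf q}^{-k}$ for $k\ge1$.

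We equip the set of faces of a map $\m$ with two distances. The first is the graph distance $\dg$ of the dual map. The second is the first passage percolation (fpp) distance $\df$, for which the dual edges have independent exponential lengths of mean one.

For the primal graph distance, scaling limits are known in the Brownian case \cite{LG13,Mie13} and for maps with large faces \cite{CMR25}. Less is known for the dual distances. Budd and Curien \cite{BC17} found a phase transition at $a=2$ for the growth of balls (see \cite{BCM18} for $a=2$), and conjectured that for $a>2$ the maps converge to spaces which they called stable spheres. The distances \emph{to the root} have a scaling limit described by growth-fragmentations \cite{BBCK18,Kam23b,BCR24}.

The closest earlier work is that of Kammerer \cite{Kam24}. Let $\mathcal T(\m)$ be the tree of fpp geodesics to $f_r$. Theorem 1.5 of \cite{Kam24} states that the distances between the largest faces, \emph{measured in $\mathcal T(\m)$} and multiplied by $\ell^{2-a}$, converge to those of a countable metric space $(2c_ap_{\bf q})^{-1}\mathcal T_a$, where $c_a=\pi/\Gamma(a)$. Section 6 of that paper builds a space $\mathcal D_a$ by adding shortcuts to $\mathcal T_a$, and conjectures that it is the limit of the map itself. More recently, Kammerer, Kavvadias, Miller and Tian \cite{KKMT26} constructed and characterized a conformally invariant metric on the loops of $\mathrm{CLE}_4$. They expect it to describe the case $a=2$, but their results concern the continuum only.

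\subsection{Main results}

Let $f_1,f_2,\dots$ be the faces of $\m$, root face included, ranked by non-increasing size. In Subsection \ref{ss:limit} we define a random countable metric space $\mathcal D=(\{\omega_i;\,i\ge1\},D)$. It is the space $(2c_ap_{\bf q})^{-1}\mathcal D_a$ of \cite{Kam24}. Our first result replaces the tree distance by the true distance, and proves Conjecture 6.2 of \cite{Kam24}.

\begin{theorem}\label{th:fpp}
Let $a\in(3/2,5/2)$. For the product topology,
$$
\text{under }\P^{(\ell)},\qquad
\left(\ell^{2-a}\df(f_i,f_j)\right)_{i,j\ge1}
\mathop{\longrightarrow}\limits_{\ell\to\infty}^{(\mathrm d)}
\left(D(\omega_i,\omega_j)\right)_{i,j\ge1}.
$$
\end{theorem}

In the dilute case we control all the faces, and the graph distance as well. Set
$$
\mu=1+\frac12\sum_{k\ge1}(2k-1)\nu(-k).
$$

\begin{theorem}\label{th:GH}
Let $a\in(2,5/2)$. Under $\P^{(\ell)}$,
\begin{equation}\label{eq:prop}
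\ell^{2-a}\max_{f,f'}\left|\dg(f,f')-\mu\,\df(f,f')\right|\mathop{\longrightarrow}\limits_{\ell\to\infty}^{(\P)}0.
\end{equation}
The completion $\overline{\mathcal D}$ of $\mathcal D$ is a.s.\ compact and, jointly for the Gromov--Hausdorff topology,
$$
\big(\mathrm{Faces}(\m),\ell^{2-a}\df\big)\mathop{\longrightarrow}\limits_{\ell\to\infty}^{(\mathrm d)}(\overline{\mathcal D},D),
\qquad
\big(\mathrm{Faces}(\m),\ell^{2-a}\dg\big)\mathop{\longrightarrow}\limits_{\ell\to\infty}^{(\mathrm d)}(\overline{\mathcal D},\mu D).
$$
\end{theorem}

This proves Conjecture 6.3 of \cite{Kam24}. The analogue of \eqref{eq:prop} for triangulations is due to Curien and Le Gall \cite{CLG19}. We also obtain the stronger form of the convergence of the tree which was predicted in \cite{Kam24}.

\begin{corollary}\label{cor:tree}
Let $a\in(2,5/2)$. Under $\P^{(\ell)}$, the tree $\ell^{2-a}\mathcal T(\m)$ converges in distribution to the completion of $(2c_ap_{\bf q})^{-1}\mathcal T_a$ for the Gromov--Hausdorff topology.
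\end{corollary}

\subsection{Perspectives}

We do not treat the graph distance at $a=2$ (Conjecture 6.4 of \cite{Kam24}), nor do we identify $\mathcal D$ in that case with the metric of \cite{KKMT26}. In the dilute case, we leave open whether $\overline{\mathcal D}$ is a topological sphere, as well as the convergence of maps conditioned on their number of vertices.

\subsection{Techniques}

The general strategy goes back to Le Gall \cite{LG13} and Miermont \cite{Mie13}, and is also that of \cite{CMR25,KKMT26}: one approximates a geodesic $\gamma$ by a bounded number of pieces of geodesics to the root. We do this directly in the discrete map. The approximating paths then converge thanks to the time reversal and the coalescing flow of \cite{Kam24}.

When $a\le2$, a three-arm estimate shows that geodesics to the root can leave $\gamma$ only at macroscopic faces. When $a>2$, we show that most of $\gamma$ is covered by \emph{gates}. These are segments which geodesics to the root can leave only through their two ends. They play the same role as the annuli crossed by two loops in \cite{KKMT26}, but we produce them differently, by delaying the growth of a ball along two arcs. What remains of $\gamma$ is handled by an exploration in which large faces are frozen. A counting argument lets us require that $\dg\le(\mu+o(1))\df$ between the ends of each gate, and this leads to \eqref{eq:prop}. We often exchange the root with another face, an idea taken from \cite{Kam23a}.

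\subsection{Plan of the paper}

Section \ref{s:peeling} presents the explorations. Section \ref{s:limit} defines $\mathcal D$ and reduces Theorem \ref{th:fpp} to an approximation statement, which Section \ref{s:dense} proves for $a\le2$. Gates are constructed in Section \ref{s:gates}, and Section \ref{s:dilute} concludes in the dilute case.

\section{Peeling explorations with frozen edges}\label{s:peeling}

From now on $d=\df$, and ``geodesic'' refers to $d$. We see the dual map as a metric graph. Geodesics between faces are a.s.\ unique. The \emph{height} of a point is $H(x)=d(f_r,x)$, and a face $x$ \emph{descends} from a face $u$ if $u$ lies on the geodesic from $x$ to $f_r$. Constants $c,C>0$ may depend on $\bf q$ and on the parameters declared fixed.

\subsection{Partition functions}

Set $\w(p)=c_{\bf q}^{-p}W^{(p)}\asymp(1+p)^{-a}$ and, for $p,l\ge1$,
$$
h^\downarrow(p)=4^{-p}\binom{2p}p,\qquad h^\uparrow(p)=2p\,h^\downarrow(p),\qquad
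h_l(p)=h^\downarrow(p)h^\downarrow(l)\frac p{p+l}\asymp\frac{\sqrt{p/l}}{p+l}.
$$
In particular $h_l(p)\le C/l$. We extend $h^\uparrow$ and $h_l$ by zero to $p\le0$, except that $h_l(-l)=1$. The following facts can be found in \cite{Cur23}; see also \cite[Sections 2.2, 3.1 and 3.4]{Kam24}.
\begin{itemize}
\item The functions $h^\uparrow$ and $h_l$ are $\nu$-harmonic on the positive integers.
\item The maps with $|f_r|=p$ and an unweighted \emph{target} face $\square\ne f_r$ of size $l$ have total weight $\frac12h_l(p)c_{\bf q}^{p+l}$. We write $\P^{(p)}_l$ for their Boltzmann law. For any admissible $\bf q$, the maps with $|f_r|=p$ and a marked vertex have total weight $h^\downarrow(p)c_{\bf q}^p$.
\item If $S$ is the $\nu$-random walk, then $(S_{\lfloor\ell^{a-1}t\rfloor}/\ell)_{t\ge0}$ converges to a strictly $(a-1)$-stable process with jumps of both signs. Moreover,
\begin{equation}\label{eq:nu}
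\nu(-k)\asymp k^{-a},\qquad\nu([k,\infty))\sim c\,k^{1-a},\qquad\Big|\sum_{|j|\le k}j\nu(j)\Big|\le Ck^{2-a}.
\end{equation}
\end{itemize}
The last bound expresses that the walk converges without centering. For $a>2$ it implies that $\nu$ has mean zero.

If $F\ge0$ does not depend on the root edge, then exchanging the two distinguished faces gives
\begin{equation}\label{eq:reroot}
\E^{(\ell)}\sum_{u\ne f_r,\,|u|=k}F(\m,f_r,u)=m_\ell(k)\,\E^{(\ell)}_kF(\m,f_r,\square)=m_\ell(k)\,\E^{(k)}_\ell F(\m,\square,f_r),
\end{equation}
where $m_\ell(k)=c_{\bf q}\nu(k-1)h_k(\ell)/(2\w(\ell))$. Note that $kh_k(\ell)=\ell h_\ell(k)$. Summing over $k$,
\begin{equation}\label{eq:count}
\E^{(p)}\#\{u\ne f_r;\ |u|\ge K\}\le C(p/K)^{a+1/2}.
\end{equation}

We will also use that $\w$ is non-increasing and that, for $\mathsf h\in\{\w,h^\uparrow,h_l\}$,
\begin{equation}\label{eq:reg}
|\mathsf h(p+k)/\mathsf h(p)-1|\le C|k|/p\qquad\text{if }|k|\le p/2.
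\end{equation}
Only $\w$ requires a comment. Apply the formula for pointed maps to the weights $(s^{k-1}q_k)$, use Euler's relation and integrate over $s\in[0,1]$. This gives $\w(p)=h^\downarrow(p)\int_0^1x(s)^pds$ for some function $x\ge0$. The integral is of order $p^{1/2-a}$, so $x\le1$ a.e. The integral is thus convex and non-increasing in $p$, and its increments are $O(p^{-1/2-a})$.

\subsection{The explorations and their laws}

An exploration starts from the root face. The unexplored region consists of finitely many holes, and each edge on the boundary of a hole is \emph{active} or \emph{frozen}. Water runs at unit speed along the dual edge of each active edge. When it reaches an unexplored face, this face is discovered. Its other edges, declared all active or all frozen, replace the active edge and are its children. When the water reaches a frozen edge, or meets water coming from another active edge, the two edges are glued and the hole splits in two.

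An edge counts among its own descendants. In each hole, the descendants of an arc of edges form an arc. The descendants of a face are those of the edges created at its discovery. In the \emph{uniform exploration} all edges are active, so that each point $x$ is wetted at time $H(x)$.

By lack of memory, this is the branching peeling process of \cite{Bud16,Cur23}, each active edge being peeled at rate one. Given the past, the holes are filled with independent Boltzmann maps with fresh exponential lengths. A hole is \emph{free} if it does not contain the target. Take $\mathsf h=\w$ for a free hole and $\mathsf h=h_l$ for the target hole. In a hole with $2p$ edges, the transitions are as follows.
\begin{itemize}
\item For $k\ge0$, each active edge discovers a face of size $k+1$ at rate $\nu(k)\mathsf h(p+k)/\mathsf h(p)$. We call this a \emph{$k$-discovery}; it adds $2k$ edges to the hole.
\item For each arc $J$ of $2k$ edges, each active end of $J$ is glued to the other end at rate $\frac12\nu(-k)\mathsf h(p-k)/\mathsf h(p)$. We say that $J$ is \emph{removed}. Its $2k-2$ inner edges bound a new free hole.
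\item In the target hole, each active edge discovers $\square$ at rate $\nu(-p-l)/h_l(p)$, and the hole becomes free.
\end{itemize}
In a free hole, the two arcs joining a pair of edges describe the same gluing, which is counted once. Its rate is of order $(1+\min(k,p-k))^{-a}$.

Let $P_t$ be the half-perimeter of the target hole at time $t$. We use two reference dynamics, which differ from $\P^{(p)}_l$ only in this hole. Under $\Q^{(p)}$, the ratios of $\mathsf h$ are replaced by $1$, so that the half-perimeter follows a $\nu$-walk, and the process is killed when this walk leaves the positive integers. Under $\Q^{(p)}_l$, the jump to $-l$ is not a killing but the discovery of $\square$, and its rate is multiplied by $l$. All functionals are set to zero after killing.

If $E$ depends on the exploration up to a stopping time $t$, then
\begin{equation}\label{eq:Q}
\P^{(p)}_l(E,\ \square\text{ undiscovered at }t)=\frac{\Q^{(p)}[h_l(P_t);E]}{h_l(p)}\le\frac{C}{lh_l(p)}\Q^{(p)}(E,\text{ alive at }t),
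\end{equation}
and the last prefactor is bounded when $p\asymp l$. For the uniform exploration we deduce that
\begin{equation}\label{eq:near}
\P^{(p)}_l(H(\square)\le t)=\frac1{h_l(p)}\int_0^t\Q^{(p)}[2P_s\nu(-P_s-l)]\,ds\le\frac{Ct\,l^{1-a}}{h_l(p)}.
\end{equation}

The rate added in $\Q^{(p)}_l$ is at most $2P_tl\nu(-P_t-l)\le Cl^{2-a}$. So, up to a fixed time $t$, the density of $\P^{(p)}_l$ with respect to $\Q^{(p)}_l$ is at most $Ce^{Ctl^{2-a}}/(lh_l(p))$, whether or not $\square$ has been discovered. Together with \eqref{eq:reroot}, this shows that for an event $E$ determined by time $t$,
\begin{equation}\label{eq:first}
\E^{(\ell)}\#\{u\ne f_r;\ |u|=k,\ E\text{ holds for the exploration from }u\}\le Ce^{Ct\ell^{2-a}}\ell^a\,\frac{\nu(k-1)}k\,\Q^{(k)}_\ell(E).
\end{equation}
Here the map is re-rooted at a uniform edge of $u$, and the former root face is the target.

The \emph{drift} of a functional is the sum, over all transitions, of the rate times the increment. Consider an arc of $Z$ active edges, in a free hole or in the target hole under a reference dynamics. The \emph{small events} of this arc are the $k$-discoveries by its edges and the removals of its sub-arcs of $2k$ edges, with $k\le Z/8$.

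\begin{lemma}\label{l:small}
The small events contribute at most $CZ^{2-a}\sup_{[Z/2,2Z]}(Z|\phi'|+Z^2|\phi''|)$ to the drift of $\phi(Z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:reg}, they change $Z$ by $2k$ at rate $Z\nu(k)(1+O(|k|/Z))$ for $|k|\le Z/8$. By \eqref{eq:nu}, the first two moments of these rates are $O(Z^{3-a})$ and $O(Z^{4-a})$. Apply Taylor's formula.
\end{proof}

\subsection{The geodesic to the target}

Consider the uniform exploration under $\P^{(p)}_l$, with filtration $(\mathcal F_t)$. Let $\gamma$ be the geodesic from $f_r$ to $\square$, parametrized by the height. For $t<H(\square)$, it enters the target hole through an edge $e_t$. Since $e_s$ is the ancestor of $e_t$ for $s\le t$, the $\sigma$-fields $\mathcal G_t=\mathcal F_t\vee\sigma(e_t)$ form a filtration. The next lemma is a form of Equation (2.5) of \cite{Kam24}.

\begin{lemma}\label{l:spine}
Let $t$ be an $(\mathcal F_s)$-stopping time. Given $\mathcal F_t$, on $\{t<H(\square)\}$, the edge $e_t$ is uniform and independent of the map filling the target hole, seen up to the position of its root edge. In the filtration $(\mathcal G_t)$, the $k$-discoveries of faces of $\gamma$ occur at rate
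$$
(2k+1)\nu(k)\,\frac{h_l(P_t+k)/(P_t+k)}{h_l(P_t)/P_t}\le(2k+1)\nu(k).
$$
If $a>2$ and $K\ge1$, the total rate for faces of size at least $K$ is at most $CK^{2-a}$, and it is at least $cK^{2-a}$ when $P_t\ge K/2$.
\end{lemma}

\begin{proof}
The first claim holds because $\P^{(p)}_l$ is invariant when the root edge is moved along the root face. Hence, given $\mathcal G_t$, the unexplored map still has law $\P^{(P_t)}_l$ up to rooting. In this map, $k$-discoveries occur at rate $2P_t\nu(k)h_l(P_t+k)/h_l(P_t)$. By the first claim, the new face is on $\gamma$ with probability $(2k+1)/(2P_t+2k)$. The bounds follow from \eqref{eq:nu}, since $h_l(p)/p$ is decreasing and changes by a bounded factor when $p$ doubles.
\end{proof}

\begin{lemma}\label{l:tight}
\begin{enumerate}
\item[(i)] For all $p,l,L\ge1$, the expected number of steps made by $P$ from $[L,2L]$ is at most $CL^{a-1}$, and the expected time spent there is at most $CL^{a-2}$.
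\item[(ii)] Fix $M>1$ and let $p,l\in[\ell/M,M\ell]$. Then $\sup P/\ell$, $\ell/\inf P$, $\ell^{2-a}H(\square)$ and $\ell^{1-a}$ times the number of steps of $P$ are tight.
\item[(iii)] In the same setting, during the first $o(\ell^{a-1})$ steps, and hence up to any time $o(\ell^{a-2})$, with probability tending to one the target is undiscovered and $P=(1+o(1))p$.
\end{enumerate}
\end{lemma}

\begin{proof}
At each visit to $[L,2L]$, the $\nu$-walk leaves the positive integers with probability at least $cL^{1-a}$. As $h_l$ varies by a bounded factor on $[L,2L]$, we get (i) from the Markov property at the first visit and the equality in \eqref{eq:Q}. The same equality shows that $P$ visits a set $B$ with probability at most $\sup_Bh_l/h_l(p)$, which together with (i) gives (ii). For (iii), use \eqref{eq:Q}, the invariance principle for $S$, and the fact that a step discovers $\square$ with probability $O(\ell^{1-a})$ when $P\asymp\ell$.
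\end{proof}

\section{Scaling limit of the shortcuts}\label{s:limit}

\subsection{The limiting space}\label{ss:limit}

The construction is that of \cite{Kam24}, presented in a way which suits our proof. For $z>0$, $u\in[0,1]$ and $x\in\mathbb R$, let
$$
F_{z,u}(x)=x-\{x-u\}+z\big(\{x-u\}-(1-1/z)_+\big)_++\tfrac12\big(1-\min(z,1/z)\big),
$$
where $\{\cdot\}$ is the fractional part. This map is non-decreasing and induces a map of $\mathbb R/\Z$. If $z>1$, it collapses the arc $[u,u+1-1/z]$. If $z<1$, its image omits the arc $[F_{z,u}(u)+z,F_{z,u}(u)+1)$. The following estimate is the Yamada--Watanabe argument, as used in \cite{LP12}.

\begin{lemma}\label{l:YW}
Let $z_1,\dots,z_n>0$ satisfy $\sum(z_i-1)^2\le M$, let $\mathcal S\subset\{1,\dots,n\}$, and let each $U_i$ be uniform and independent of the past. Consider adapted sequences such that $Y_i=F_{z_i,U_i}(Y_{i-1})+e_i$, while $Y'_i=F_{z_i,U_i}(Y'_{i-1})$ for $i\notin\mathcal S$ and $Y'_i=Y'_{i-1}$ for $i\in\mathcal S$. Then, for every $\kappa>0$,
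$$
\E|Y_n-Y'_n|\le\E|Y_0-Y'_0|+\sum_i\E|e_i|+C(1+M)\kappa+C_\kappa\sum_{i\in\mathcal S}(z_i-1)^2.
$$
\end{lemma}

\begin{proof}
We have $F_{z,u}(x)-x=G_z(x-u)$, where $G_z$ is $1$-periodic with mean zero, and its supremum and its variation over a period are at most $2|z-1|$. Hence
$$
\E\big(G_z(x-U)-G_z(x'-U)\big)^2\le C(z-1)^2|x-x'|.
$$
Choose an even convex $C^2$ function with $|x|-\kappa\le\psi(x)\le|x|$, $|\psi'|\le1$ and $\psi''(x)\le\min(\kappa/|x|,C_\kappa)$. The term $e_i$ increases $\E\psi(Y-Y')$ by at most $\E|e_i|$. Apart from this term, a step in $\mathcal S$ increases it by at most $C_\kappa(z_i-1)^2$.

A step outside $\mathcal S$ turns a difference $\Delta\ne0$ into a difference $\Delta'$ with mean $\Delta$ and $\Delta\Delta'\ge0$. Since $|\Delta+t(\Delta'-\Delta)|\ge(1-t)|\Delta|$, Taylor's integral formula bounds the mean increase by $\kappa\E(\Delta'-\Delta)^2/|\Delta|\le C\kappa(z_i-1)^2$. It remains to sum over $i$.
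\end{proof}

In the uniform exploration under $\P^{(\ell)}$, a \emph{cell} is obtained by following the larger hole at each gluing; the smaller hole starts a new, conditionally independent, cell. We use the following result, see \cite[Proposition 6.6]{BBCK18} and \cite[(4.2) and (4.3)]{Kam24}. If the initial half-perimeter of a cell is $\sim x\ell$, then its half-perimeter after $\lfloor\ell^{a-1}s\rfloor$ steps, divided by $\ell$, converges for the $J_1$ topology to a positive self-similar Markov process $X(s)$ started from $x$. Jointly, as long as $X>0$, the time taken by these steps, divided by $\ell^{a-2}$, converges to $\int_0^sds'/(2X(s'))$.

Start a copy of $X$ from $1$, at height $0$. Recursively, let each negative jump $-y$ start an independent copy from $y$. The height $H$ of a jump made at time $s$ is the birth height of its cell plus $\int_0^sds'/(2X(s'))$. The points of $\mathcal D$ are the positive jumps of all the cells, together with a root of size $1$ and height $0$. Their sizes are distinct and can be ranked, and their heights are distinct \cite[Section 5]{Kam24}. We call them $\omega_1,\omega_2,\dots$ by decreasing size.

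Give each jump an independent uniform mark $U$, and the map $F_{z,U}$ with $z=X(s)/X(s-)$. A \emph{trajectory} runs backward along a cell by applying these maps in reverse chronological order. This infinite composition is the limit in probability, as $\theta\to0$, of the compositions over the jumps with $|z-1|>\theta$; the limit exists by Lemma \ref{l:YW}. A trajectory which is at $y$ at the birth of its cell continues in the parent cell, from the point at fraction $\{y\}$ of the omitted arc.

Each positive jump emits one trajectory, from $F_{z,U}(U)$. Each negative jump emits two, from the two ends of the omitted arc. A trajectory \emph{passes through} a positive jump if it arrives in the collapsed arc, and every trajectory passes through the root.

For $u\ne v$ in $\mathcal D$, set $\Lambda(u,v)=|H(u)-H(v)|$ if the trajectory of one passes through the other. Otherwise, set
$$
\Lambda(u,v)=\inf_x\big(2H(x)-H(u)-H(v)\big)\in(0,\infty],
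$$
where $x$ ranges over the negative jumps having one trajectory through $u$ and the other through $v$. Let $D_N(u,v)$ be the minimum of $\sum_k\Lambda(u_{k-1},u_k)$ over the chains from $u$ to $v$ in $\{\omega_1,\dots,\omega_N\}$, and let $D=\lim_{N}D_N$. It is a distance, since $|H(u)-H(v)|\le D(u,v)\le H(u)+H(v)$.

\begin{remark}\rm
Let us compare with \cite{Kam24}; this is not used in the proofs. With It\^o's formula, the computation of Lemma \ref{l:YW} shows that our flow solves the equation of \cite[Section 4.2]{Kam24}. Our heights are the Lamperti-transformed times of \cite[Section 5.1]{Kam24} divided by $2c_ap_{\bf q}$, where the integrand has to be read as $\mathcal X_w^{a-2}$ to agree with (4.3) there. In these units, each shortcut of \cite[Section 6]{Kam24} is at least as long as $\Lambda$ between its ends. By \cite[Lemma 5.1]{Kam24}, the tree distance is the infimum of $\Lambda(u,y)+\Lambda(y,v)$ over the common ancestors $y$. Conversely, each term defining $\Lambda$ is the length of a tree path, or of two tree paths and one shortcut. Hence $D=(2c_ap_{\bf q})^{-1}d_{\mathcal D_a}$.
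\end{remark}

\subsection{The discrete shortcuts are macroscopic}

For two faces $u\ne v$ of $\m$, let $\Lambda_\m(u,v)=d(u,v)$ if one descends from the other. Otherwise, let $\Lambda_\m(u,v)=2t-H(u)-H(v)$, where $t\le\infty$ is the first time at which the uniform exploration glues a descendant of $u$ to a descendant of $v$. Then $\Lambda_\m\ge d$. Moreover, if a dual edge $e$ joins a face $x$ descending from $u$ to a face $y$ descending from $v$, then
\begin{equation}\label{eq:updown}
\Lambda_\m(u,v)\le d(u,x)+\mathrm{length}(e)+d(y,v).
\end{equation}
We have to check that the first gluing survives in the scaling limit.

\begin{lemma}\label{l:contact}
Split the boundary of a free hole into four consecutive non-empty arcs $I,A,I',B$, where $A$ and $B$ have at least $z$ edges, and run the uniform exploration. Let $\zeta$ be the first time at which a descendant of $I$ is glued to a descendant of $I'$, or no hole contains descendants of both. Before $\zeta$, exactly one hole contains both. For $2\le y\le z/2$, the probability that at some time before $\zeta$ one of $A,B$ has at most $y$ descendants in this hole is at most $C/\log(z/y)$.
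\end{lemma}

\begin{proof}
We use the same letters for the four arcs in this hole and for their lengths, and we stop when $Z=\min(A,B)\le y$. Let $\phi(x)=(1+x)^{-1/2}$. We claim that the transitions which do not trigger $\zeta$ give $\phi(A)$ a drift at most $CZ^{3/2-a}$. Lemma \ref{l:small} handles the small events of $A$, and the other discoveries do not increase $\phi(A)$. The removals of the other sub-arcs of $A$, sorted by the number $j$ of edges left in $A$, contribute at most
$$
C\sum_{j<A}(j+1)\big(A^{-a}+(j+B)^{-a}\big)\phi(j).
$$
The gluings of an edge of $A$ to an edge of $I\cup I'$ contribute at most
$$
C\sum_{j<A}\big((A-j)^{1-a}+(j+B)^{1-a}\big)\big(\phi(j)-\phi(A)\big).
$$
In both sums, the two terms correspond to the two arcs joining the glued edges. Since $3/2<a<3$, both sums are $O(A^{3/2-a}+B^{3/2-a})$, and the claim follows. The same holds for $\phi(B)$. By concavity, the process $\Psi=\log(1+(\phi(A)+\phi(B))/\phi(z))$, set to zero at $\zeta$, has drift at most $CZ^{2-a}$.

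On the other hand, $\zeta$ occurs at rate at least $cZ^{2-a}$. Indeed, if $I,I'\ge Z$, then at least $cZ^2$ pairs in $I\times I'$ are at odd distance at most $3Z$. Otherwise this is true of pairs in $A\times B$. Gluing any such pair triggers $\zeta$. The integral of the rate of $\zeta$ up to time $\zeta$ has mean at most one. So the stopped value of $\Psi$ has mean at most $\log3+C$, and Markov's inequality concludes.
\end{proof}

\subsection{Convergence of the shortcuts}

\begin{proposition}\label{p:Lambda}
The maps of law $\P^{(\ell)}$ can be coupled with $\mathcal D$ in such a way that, in probability, $|f_i|/\ell$ converges to the size of $\omega_i$, $\ell^{2-a}H(f_i)\to H(\omega_i)$, and $\ell^{2-a}\Lambda_\m(f_i,f_j)\to\Lambda(\omega_i,\omega_j)$ in $[0,\infty]$ for all $i\neq j$.
\end{proposition}

\begin{proof}
\emph{Step 1: the coupling.} By Skorokhod's theorem, applied generation by generation, we may assume that the cells converge a.s. Each jump of the limit then has, for large $\ell$, a \emph{partner} step, whose rescaled size, height and child cell converge to its own.

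Given the half-perimeters $P(i)$ of a discrete cell, its steps, read backward, take place at independent uniform locations \cite[Proposition 2.1]{Kam24}. We realize these locations with uniform marks. Represent the edges after $i+1$ steps by $2P(i+1)$ equally spaced points of $\mathbb R/\Z$, starting from a uniformly rotated configuration at the end of the cell. Let $z=P(i+1)/P(i)$ and let $U$ be the mark.

For a $k$-discovery, the new face consists of the first $2k+1$ points after $U$. The map $F_{z,U}$ sends the last of them, and all the points outside the face, to $2P(i)$ equally spaced points. It sends the first $2k$ within $1/(2P(i))$ of the point representing their parent. For a removal, we apply $F_{z,U}$ and complete the configuration with the removed edges, which lie in the omitted arc. The boundary of the child cell is cut at $0$ and inserted there; by rotation invariance, this gluing is uniform.

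Thus the successive ancestors of an edge follow the recursion of Lemma \ref{l:YW}, with $\E|e_i|\le\min((z-1)_+,1)/P(i)$. We give their own marks to the partners of a slowly growing finite set of jumps, and fresh marks to the other steps.

\emph{Step 2: ancestors.} The transition probabilities of a cell are at most $C\nu(k)$. So, over at most $M\ell^{a-1}$ steps made above $\eta\ell$,
$$
\E\sum(z-1)^2{\bf 1}_{|z-1|\le\theta}\le C_{M,\eta}\,\theta^{3-a}
\qquad\text{and}\qquad
\E\sum|e_i|\le C_{M,\eta}\,\ell^{(a-3)/2},
$$
the second bound coming from the Cauchy--Schwarz inequality. The compositions over the finitely many jumps with $|z-1|>\theta$ converge, because each mark is independent of the incoming position and so a.s.\ avoids it. Apply Lemma \ref{l:YW} given the perimeters, and let $\ell\to\infty$, then $\theta\to0$, then $\kappa\to0$. We find that the position of a discrete trajectory at a given partner, or at the birth of the cell, converges in probability.

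The limiting position at birth is uniform modulo one, so we can iterate in the parent cell. A limiting position is a.s.\ not an end of the next collapsed arc. Hence, with probability tending to one, a given trajectory passes through a given positive jump if and only if the corresponding geodesic passes through the partner face.

\emph{Step 3: nothing is lost.} A \emph{line} is a sequence of holes starting from the initial one, each produced from the previous one by a single step. By the transition rates, the expected number of lines with half-perimeters $\ell=p_0,p_1,\dots,p_n\ge1$ is
\begin{equation}\label{eq:m21}
\frac{\w(p_n)}{\w(\ell)}\prod_{i<n}\nu(p_{i+1}-p_i).
\end{equation}
Call a line \emph{$\eta$-visible} if it stays above $\eta\ell$. The ratio in \eqref{eq:m21} is then at most $C\eta^{-a}$, and each change of cell along the line is a jump of size at least $\eta\ell$. By the invariance principle for $S$, the maximal length of an $\eta$-visible line divided by $\ell^{a-1}$ is tight, and so is its maximal number of changes of cell. Consider the steps at the end of $\eta$-visible lines which create a face, or two holes, of size at least $\eta\ell$. It follows that, outside an event of arbitrarily small probability, they are all partners of jumps from a finite set which does not depend on $\ell$.

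Stop the lines when they go below $\eta\ell$. By \eqref{eq:m21} and \eqref{eq:count}, the stopped holes contain on average at most $C\eta^{1/2}\vp^{-a-1/2}$ faces of size at least $\vp\ell$. Letting $\eta\to0$, we see that $f_i$ is the partner of $\omega_i$ with probability tending to one. Step 2 now gives all the assertions, except for the lower bound on $\Lambda_\m(u,v)$ when neither face descends from the other.

List in chronological order the faces of size at least $\vp\ell$ discovered on $\eta$-visible lines; their number is tight. Let $u$ come before $v$ in this list, with $v$ not descending from $u$. If $u$ has no descendant in the hole where $v$ is discovered, then $\Lambda_\m(u,v)=\infty$. Otherwise, the descendants of $u$ and $v$ are separated by two arcs $A$ and $B$. As the peeled edge is uniform, the probability that this case occurs and one of the two arcs is shorter than $\eta'\ell$ is at most $C\eta'/\eta$.

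By Lemma \ref{l:contact}, up to a further error $C/\log(\eta'/\eta'')$, both arcs keep at least $2\eta''\ell$ edges until the first gluing between descendants of $u$ and $v$, if there is one. This gluing puts $A$ and $B$ in different holes. It therefore occurs on an $\eta''$-visible line and creates two holes of size at least $\eta''\ell$. So it is the partner of a jump from a finite set, and Step 2 gives the lower bound.
\end{proof}

\subsection{Reduction to an approximation of geodesics}

Define $d_N$ from $\Lambda_\m$ and $\{f_1,\dots,f_N\}$ as $D_N$ was defined from $\Lambda$. Then $d_N\ge d$. The rest of the paper is mostly devoted to the following statement.

\begin{proposition}\label{p:approx}
For all $i\ne j$ and $\delta>0$,
$$
\lim_{N\to\infty}\limsup_{\ell\to\infty}\P^{(\ell)}\big(d_N(f_i,f_j)>d(f_i,f_j)+\delta\ell^{a-2}\big)=0.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:fpp}]
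In the coupling of Proposition \ref{p:Lambda}, we have $\ell^{2-a}d_N(f_i,f_j)\to D_N(\omega_i,\omega_j)$ in probability. As $D_N\downarrow D$, Proposition \ref{p:approx} gives $\ell^{2-a}d(f_i,f_j)\to D(\omega_i,\omega_j)$ in probability.
\end{proof}

By \eqref{eq:count}, to prove Proposition \ref{p:approx} it is enough to find a nearly optimal chain among the faces whose size exceeds a small multiple of $\ell$. Once this threshold is chosen, we call these faces \emph{large}. They cut a geodesic between two large faces into \emph{stretches}.

A stretch $x_0,\dots,x_m$ is \emph{good} if each of its inner faces descends from $x_0$ or from $x_m$. In this case
\begin{equation}\label{eq:good}
\Lambda_\m(x_0,x_m)=d(x_0,x_m).
\end{equation}
Indeed, take the largest $k<m$ such that $x_k$ descends from $x_0$, and apply \eqref{eq:updown} to the edge from $x_k$ to $x_{k+1}$.

\section{The dense and critical cases}\label{s:dense}

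In this section $a\le2$. Fix $\vp\in(0,1)$, $T>0$ and $\theta\in(a/3,a-1)$; this interval is not empty because $a>3/2$. A face $x\ne f_r$ is a \emph{tripod} if three geodesics of length at most $T\ell^{a-2}$, with distinct first edges, join $x$ to faces of size at least $\vp\ell$.

\begin{lemma}\label{l:tripod}
Under $\P^{(\ell)}$, the expected number of tripods of size at most $\eta\ell$ is at most $C\eta^{3\theta-a}$.
\end{lemma}

\begin{proof}
Run the uniform exploration under $\Q^{(k)}_\ell$, and let $I_1,I_2,I_3$ be disjoint arcs of the root face. Family $i$ consists of the descendants of $I_i$. We first show that
\begin{equation}\label{eq:three}
\Q^{(k)}_\ell\big(\text{each family discovers a face of size}\ge\vp\ell\text{ by time }T\ell^{a-2}\big)\le C\prod_{i=1}^3(\#I_i/\ell)^\theta.
\end{equation}

If a family occupies a whole hole, we cut it anywhere to see it as an arc. A transition is \emph{internal} to a family if it is a discovery by one of its edges, or the removal of a sub-arc of one of its arcs. After an internal removal, we reveal the content of the new hole at once and stop following this hole.

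Let $L=c_0\vp\ell$, where $c_0$ is a small constant. Family $i$ \emph{wins} when one of its arcs has at least $L$ edges, or when one of its revealed holes contains a face of size at least $\vp\ell$. On the event in \eqref{eq:three}, all three families win by time $T\ell^{a-2}$. Let $Y_i=1$ once family $i$ has won. Before that, let $Y_i=\sum(Z/L)^\theta$, where $Z$ ranges over the lengths of its arcs.

Each of the following classes of transitions contributes at most $C\ell^{2-a}(Z/L)^\theta$ to the drift of $Y_i$, for a given arc of length $Z<L$. We use that $Z^{2-a}\le\ell^{2-a}$.
\begin{itemize}
\item \emph{Small events.} Apply Lemma \ref{l:small}. By \eqref{eq:count}, the holes that they reveal add at most $CZ\sum_{j\le Z}j^{-a}(j/L)^{a+1/2}\le CZ^{2-a}(Z/L)^\theta$.
\item \emph{Other internal removals.} They decrease $(Z/L)^\theta$ by a fixed proportion, and reveal a winning hole with probability at most $C(c_0Z/L)^{a+1/2}$. Their mean effect is negative for $c_0$ small.
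\item \emph{Other discoveries.} Since $\theta<a-1$, they add at most $CZ\sum_{j>Z/8}\nu(j)(j/L)^\theta\le CZ^{2-a}(Z/L)^\theta$. The arc discovers the target at rate at most $CZ\ell^{1-a}\le C\ell^{2-a}(Z/L)^\theta$.
\item \emph{Non-internal gluings.} Such a gluing leaves $Z'$ and $Z''$ edges of the arc in the two holes, and adds at most $(y/L)^\theta$, where $y=\min(Z',Z'')$. We check below that the total rate for a given $y\ge1$ is at most $Cy^{1-a}$. So the positive parts of these increments contribute at most $CZ^{2-a}(Z/L)^\theta$.
\end{itemize}
Here is the bound on the rate. If only one glued edge is in the arc, it has two possible positions, and both arcs joining the glued edges have more than $y$ edges; the rate is at most $C\sum_{j\ge y}j^{-a}$. If both are in the arc, then we are in the target hole and the removed arc contains the complement of ours. When it contains $Z''\ge y$ inner edges of our arc, it has $Z''+1$ possible positions, each with rate at most $C(Z'')^{-a}$.

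A transition internal to one family does not change the two other factors of $Y_1Y_2Y_3$. Any other gluing multiplies each $Y_i$ by at most $1+r_i$, where $r_i\in[0,1]$ is the positive part of its relative increment, and $\prod(1+r_i)-1\le4\sum r_i$. Hence $e^{-Ct\ell^{2-a}}Y_1Y_2Y_3$ is a supermartingale, which proves \eqref{eq:three}.

Now number the $2k$ edges of the root face. Among three distinct numbers, two lie in the two halves of a dyadic interval of length $2^{i+1}$ which does not contain the third. The smallest dyadic interval containing all three has length $2^{j+1}$, with $2^i<2^j\le2k$, and the third is alone in one of its halves. This gives three disjoint arcs of lengths at most $2^i,2^i,2^j$, with at most $2k/2^i$ possibilities for given $(i,j)$. As $2\theta>1$, the sum of the bounds \eqref{eq:three} over all these triples is at most $C(k/\ell)^{3\theta}$. By \eqref{eq:first} and \eqref{eq:nu}, the expectation in the lemma is at most
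$$
C\ell^a\sum_{k\le\eta\ell}\frac{\nu(k-1)}k\Big(\frac k\ell\Big)^{3\theta}\le C\eta^{3\theta-a}.
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:approx} when $a\le2$]
By Proposition \ref{p:Lambda}, we may choose $\vp$ and $T$ so that, with probability close to one, $|f_i|,|f_j|\ge\vp\ell$ and $2H(f_i)+H(f_j)\le T\ell^{a-2}$. By Lemma \ref{l:tripod}, we may then choose $\eta<\vp$ so that, with probability close to one, no face of size less than $\eta\ell$ is a tripod. Take $\eta\ell$ as the threshold, and let $\gamma$ be the geodesic from $f_i$ to $f_j$.

If $x\in\gamma$ is not large, its geodesics to $f_i$, $f_j$ and $f_r$ cannot have three distinct first edges. So its geodesic to $f_r$ starts along $\gamma$, and by iteration it follows $\gamma$ up to a large face. All the stretches are thus good, and \eqref{eq:good} gives a chain of length exactly $d(f_i,f_j)$.
\end{proof}

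\section{Gates along a geodesic in the dilute case}\label{s:gates}

From now on $a>2$. In this section we fix $M>1$ and $\kappa\in(0,1)$, we set $\mu'=(1+2\kappa)\mu$, and we work under $\P^{(p)}_l$, uniformly in $p,l\in[\ell/M,M\ell]$. Recall that $\gamma$ is the geodesic from $f_r$ to $\square$.

A \emph{gate} is a segment of $\gamma$ between two faces $g$ and $g'$, with $H(g)<H(g')$, such that:
\begin{itemize}
\item for every face $x$ of the segment and every face $y$ which does not descend from $g$, the geodesic from $x$ to $y$ contains $g$ or $g'$;
\item $\dg(g,g')\le\mu'd(g,g')$.
\end{itemize}

\subsection{Preliminaries on layers and arcs}

Recall the peeling by layers of the target hole \cite[Section 2.3]{BC17}. At the beginning of a layer all the edges are \emph{old}, and those created afterwards are \emph{new}. One always peels the old edge which follows the arc of new edges, and the layer ends when no old edge remains. A face discovered during the $j$-th layer is at graph distance $j$ from $f_r$.

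Let $P(i)$ be the half-perimeter and $\mathcal L_i$ the number of completed layers after $i$ steps, and let $\tau$ be the step which discovers $\square$. The chain $(P(i))$ has the same law as in the uniform exploration. The next lemma adapts to our setting an estimate of \cite{CLG17,BC17}.

\begin{lemma}\label{l:layers}
If $N/\ell\to\infty$ and $N=O(\ell^{a-1})$, then in probability
$$
\max_{i\le N,\ i<\tau}\Big|\mathcal L_i-\sum_{j<i}\frac\mu{2P(j)}\Big|=o(N/\ell).
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:tight} and \eqref{eq:Q}, we may work with i.i.d.\ steps and stop when $P$ leaves $[\ell/M',M'\ell]$. A step consumes $\xi$ old edges and adds $\chi$ new ones. The pair $(\xi,\chi)$ equals $(1,2k+1)$ with probability $\nu(k)$ for $k\ge0$. It equals $(2k,0)$ or $(1,1-2k)$, with probability $\nu(-k)/2$ each, for $k\ge1$. When there are not enough new edges, old ones are consumed instead.

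We have $\E\xi=\mu$, and $\E\chi=\mu>0$ because $\nu$ is centered. The extra consumption during a layer is at most minus the infimum of the $\chi$-walk, which is a.s.\ finite. So a layer starting with $2P$ edges lasts $(1+\epsilon)2P/\mu$ steps, where $\epsilon$ is bounded and $\E|\epsilon|\to0$ as $P\to\infty$.

Summing over the $O(N/\ell)$ layers gives the statement, with $P(j)$ replaced by its value at the beginning of the current layer. This replacement costs $o(N/\ell)$. Indeed, $P$ is nearly constant if $N=o(\ell^{a-1})$. If $N\asymp\ell^{a-1}$, we compare a Riemann sum of vanishing mesh with the integral of a process converging in $J_1$.
\end{proof}

\begin{lemma}\label{l:arcs}
Under $\Q^{(p)}$, for any $p\ge1$, let $Z_t$ be the number of descendants of an arc in the target hole. Suppose that at each time they are all active or all frozen. Let $\theta=a/2\in(1,a-1)$.
\begin{enumerate}
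\item[(i)] If $Z_0\ge z$, the probability that $Z$ goes below $z/2$ before time $t$ and before killing is at most $Ctz^{2-a}$.
\item[(ii)] For every $k\ge1$, we have $\Q^{(p)}[(Z_t+k)^\theta]\le e^{Ctk^{2-a}}(Z_0+k)^\theta$.
\item[(iii)] Suppose that all edges are active, that $2m<z$ and that $t\le Cz^{a-2}$. The probability that $Z_t>0$ and $P\ge z$ on $[0,t]$ is at most $CZ_0/m+e^{-ctm^{2-a}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\phi$ be smooth and non-increasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. It suffices to bound the drift of $\phi(Z/z)$ by $Cz^{2-a}$ while $Z\ge z/2$. Removals taking more than $Z/4$ edges of the arc have total rate at most $\sum_{k>Z/8}(Z+2k)\nu(-k)\le CZ^{2-a}$. The other transitions can increase $\phi(Z/z)$ only if $Z\le2z$. The small events are covered by Lemma \ref{l:small}. A removed arc which is not a sub-arc takes exactly $y\le Z/4$ edges at rate at most $Cy^{1-a}$, and $\sum_{y\le z}y^{1-a}y/z\le Cz^{2-a}$.

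(ii) Apart from the small events, only the $j$-discoveries with $j>Z/8$ increase $Z$. They contribute at most $CZ\sum_{j>Z/8}\nu(j)(j(Z+k)^{\theta-1}+j^\theta)$. With Lemma \ref{l:small}, the drift of $(Z+k)^\theta$ is at most $C(Z+k)^{\theta+2-a}\le Ck^{2-a}(Z+k)^\theta$.

(iii) Each edge disappears, by removal or killing, at rate $\sum_k2\min(k,P)\nu(-k)$. Since $\nu$ is centered, $Z$ has drift $2Z\sum_k(k-P)_+\nu(-k)\le CZz^{2-a}$ while $P\ge z$. So it reaches $m$ with probability at most $CZ_0/m$. While $Z\le m$, for each $k\in[m,2m]$ at least $m$ arcs of $2k$ edges contain ours. Our arc is thus removed at rate at least $cm^{2-a}$.
\end{proof}

\subsection{Delayed explorations}

For a small $\delta>0$ and an integer $r$, set
$$
k=\lceil\delta r\rceil,\qquad s_0=k^{a-2},\qquad s_1=2\mu's_0,\qquad t=(\delta^{1/4}r)^{a-2}.
$$
For $\delta$ small and $r$ large, $3s_1\le t/2$ and $t\le r^{a-2}/2$.

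Let $I$ be an arc of $k$ edges of the root face. Let $A$ and $B$ be the two adjacent arcs of $r$ edges, and let $O$ be the rest of the boundary. In the \emph{$I$-delayed exploration}, the edges of $A\cup B$ are frozen until time $3s_1$, and all other edges are active.

Let $g'$ be a face with $H(g')\le s_1$, whose geodesic from $f_r$ starts in $I$. We say that $g'$ is \emph{screened by $I$} if, at time $t$ of the $I$-delayed exploration:
\begin{itemize}
\item the target is undiscovered, and its hole contains descendants of $A$ and of $B$;
\item all the descendants of $I$ in this hole descend from $g'$.
\end{itemize}

\begin{lemma}\label{l:screen}
Stop the uniform exploration of a map when it discovers a face $g$ in the target hole, and let $\mathfrak u$ be the map filling this hole. Suppose that, in $\mathfrak u$, a face $g'\in\gamma$ is screened by $I$, and that $A\cup I\cup B$ consists of edges of $g$. Suppose also that a path of $\mathfrak u$, with at most $\mu'd(g,g')$ edges and length at most $s_1$, joins the boundary to $g'$. Then $g$ and $g'$ are the ends of a gate.
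\end{lemma}

\begin{proof}
View the dual of $\mathfrak u$ as a metric graph with one leaf for each boundary edge, and let $h$ be the distance to the set of leaves. Run the $I$-delayed exploration to its end. Colour each point $O$, $A$, $B$ or $I$ according to the origin of the water which reaches it first. Split the colour $I$ into $I'$ and $I^\circ$, according to whether this water went through $g'$ or not. The colour classes are closed, and a.s.\ two of them meet only at $g'$ or at the point of a gluing. The geodesic to $g'$ is wetted as in the uniform exploration.

An arc removed from the target hole before time $t$ cannot contain descendants of both $I$ and $O$, since it would contain all those of $A$ or all those of $B$. So the colours $I$ and $O$ do not meet before time $t$. As $I^\circ$ is absent from the target hole at time $t$, the colours $I^\circ$ and $O$ never meet.

A path of length at most $s_1$ from $O$ to $g'$ would be wet by time $s_1$, hence covered by the colours $O$ and $I$. This is impossible. So the path of the statement, which we may take simple, starts from $g$, and $\dg(g,g')\le\mu'd(g,g')$.

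Now suppose that a geodesic $\beta$ of the whole map avoids $g$ and $g'$, and joins a face $x$ between them to a face which does not descend from $g$. Either $\beta$ leaves $\mathfrak u$ through $O$, or it ends at a face whose closest leaf is in $O$. Let $y_*$ be its first point having a closest leaf in $O$; this point has colour $O$.

For $y\in\beta[x,y_*]$, comparing $\beta$ with the route through $g$ gives $d(x,y)\le h(x)+h(y)$. So $y$ is wet by time
$$
h(x)+d(x,y)\le2s_1+h(y)<3s_1+h(y),
$$
and its colour is neither $A$ nor $B$. If its colour were $I'$, then $h(g')+d(g',y)\le h(x)+d(x,y)$. The route from $x$ to $y$ through $g'$ would then be no longer than $\beta[x,y]$, contradicting the uniqueness of $\beta$. Thus $\beta[x,y_*]$ is covered by $I^\circ$ and $O$. It starts in $I^\circ$ and ends in $O$, so these colours meet, a contradiction.
\end{proof}

A \emph{candidate} is a face with size in $[r+1,2r+1]$. On the event $\{H(\square)>t\}$, a candidate is called \emph{useful} if:
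\begin{enumerate}
\item[(a)] the uniform exploration discovers it in the target hole during $[s_0,s_1]$;
\item[(b)] it is joined to $f_r$ by a path with at most $\mu's_0$ edges and length at most $s_1$;
\item[(c)] it is screened by some arc.
\end{enumerate}
The set of useful faces does not depend on the root edge. It is $\mathcal F_t$-measurable, because a delayed exploration wets a subset of what the uniform one wets.

\begin{lemma}\label{l:useful}
There exist $\delta,c>0$, with $\delta$ arbitrarily small, such that the expected number of useful faces on $\gamma$ is at least $c$ whenever $r$ and $\ell/r$ are large enough.
\end{lemma}

\begin{proof}
Here $o(\cdot)$ refers to the limit $r,\ell/r\to\infty$ followed by $\delta\to0$, in probability for random quantities. Constants do not depend on $\delta$. Let
$$
\mathcal N=2ps_0\,\nu([r,2r])\asymp\delta^{a-2}\ell/r,
$$
which tends to infinity. By Lemma \ref{l:tight}(iii), we may restrict to the event that up to time $t$ the target is undiscovered and $P=(1+o(1))p$. When $P=(1+o(1))p$, a step discovers a candidate with probability $(1+o(1))\nu([r,2r])$, by \eqref{eq:reg}.

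\emph{Step 1: condition (b).} The first $\lfloor(1+\kappa)2ps_0\rfloor$ steps of the peeling by layers discover $(1+\kappa+o(1))\mathcal N$ candidates. By Lemma \ref{l:layers}, with probability $1-o(1)$ they are all within graph distance $\mu's_0$ of $f_r$. Choose for each of them a shortest path for $\dg$, independently of the edge lengths. By the law of large numbers, all but $o(\mathcal N)$ of these paths have length at most $s_1$.

\emph{Step 2: condition (a).} Only $(1+o(1))\mathcal N$ candidates are discovered in the target hole before time $s_0$. Let us count those of height at most $s_1$ which are discovered in other holes. Under $\P^{(j)}$, by \eqref{eq:reroot}, the expected number of faces of size $i\in[r+1,2r+1]$ and height at most $s_1$ is
$$
m_j(i)\,\P^{(j)}_i(H(\square)\le s_1)=m_j(i)\,\P^{(i)}_j(H(\square)\le s_1).
$$
By \eqref{eq:near}, the left-hand side is at most $Cs_1\nu(i-1)j^ar^{1-a}$. For the right-hand side, we use the equality in \eqref{eq:near}, the bound $\nu(-P_s-j)\le C\w(j)$, and the bound $\Q^{(i)}[P_s]\le Ci$ from Lemma \ref{l:arcs}(ii). This gives $Cs_1\nu(i-1)j$.

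Holes of half-perimeter $j$ are cut from the target hole at rate at most $C\ell j^{-a}$. So the expected number of candidates that we are counting is at most
$$
C\ell s_1^2r^{1-a}\sum_{j\ge1}j^{-a}\min(j,j^ar^{1-a})\le C\mathcal Ns_1r^{2-a}=o(\mathcal N).
$$
Hence at least $(\kappa-o(1))\mathcal N$ candidates satisfy (a) and (b).

\emph{Step 3: condition (c).} Cover the boundary by at most $3p/k$ arcs of $k$ edges, and let $I$ be one of them. Consider a candidate which satisfies (a) and whose geodesic starts in $I$. In the $I$-delayed exploration, it is discovered at the same time, in the target hole, by a descendant of $I$. By \eqref{eq:Q}, we may estimate such discoveries under $\Q^{(p)}$. They occur at rate $Z_s\nu([r,2r])$, where $Z_s$ is the number of descendants of $I$ in the target hole.

Condition on such a discovery of a face $g'$ at time $s\le s_1$. Let $E_s$ be the event that $A$ or $B$ then has fewer than $r/2$ descendants in the hole. Outside $E_s$, by Lemma \ref{l:arcs}(i), both keep at least $r/4$ descendants until time $t$ or killing, except with probability $o(1)$.

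The other descendants of $I$ form two arcs of at most $Z_{s-}$ edges. By Lemma \ref{l:arcs}(ii), their mean lengths at time $3s_1$ are at most $C(Z_{s-}+k)$. From then on, we apply Lemma \ref{l:arcs}(iii) with $z=r/4$ and $m=\lceil\delta^{1/2}r\rceil$, noting that $tm^{2-a}\to\infty$. So the conditional probability that the process is alive at time $t$ and that $g'$ is not screened by $I$ is at most
$$
{\bf 1}_{E_s}+\min\big(1,C(Z_{s-}+k)/m\big)+o(1).
$$
By Lemma \ref{l:arcs}(i) and (ii), this bounded variable is $o(1)$ and $Z_{s-}/k$ is bounded in $\mathrm L^\theta$, uniformly in $s\le s_1$. The expected number of unscreened candidates coming from $I$ is thus $o(ks_1r^{1-a})$. Summing over $I$ gives $o(\mathcal N)$.

\emph{Step 4: conclusion.} By Lemma \ref{l:arcs}(i) and \eqref{eq:Q}, all but $o(\mathcal N)$ of the candidates satisfying (a) have at least $r$ descendants in the target hole at time $t$. Fix $\delta$ small. With probability at least $1/2$, we have $P_t\le2p$ and at least $\kappa\mathcal N/2$ useful faces have this property. By Lemma \ref{l:spine}, given $\mathcal F_t$, each of them is on $\gamma$ with probability at least $r/(4p)$. Finally $\mathcal Nr/p\asymp\delta^{a-2}$.
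\end{proof}

\begin{lemma}\label{l:window}
Let $r$ and $\ell/r$ be large enough, and let $\rho=r^{a-2}$. There is an event $E_r\in\mathcal G_\rho$, not depending on the root edge, with $\P^{(p)}_l(E_r)\ge c$, on which $\gamma([0,\rho])$ contains a gate of length at least $c\rho$ whose ends have size at least $r$.
\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{l:useful}, with $2M$ in place of $M$. Let $X$ be the number of pairs $(g,g')$ of faces of $\gamma$ with the following properties. The face $g$ comes from a $j$-discovery with $j\in[4r,8r]$, at a time $s\le\rho/2$ such that $P_s\in[p/2,2p]$. The edge $e_s$ has at least $3r$ edges of $g$ on each side. The face $g'$ is useful in the map filling the target hole at time $s$.

Then $X$ is $\mathcal G_\rho$-measurable and, by Lemma \ref{l:screen}, each pair gives a gate of length at least $s_0$. The expected number of discoveries with the required $j$, $s$ and $P_s$ is at least $cp\rho r^{1-a}$. For each of them, $e_s$ is well placed with probability at least $r/(2p)$, independently of the unexplored map, by Lemma \ref{l:spine}. So $\E X\ge c$ by Lemma \ref{l:useful}. By Lemma \ref{l:spine} again, $X$ is dominated by the square of a Poisson variable with bounded mean. The Cauchy--Schwarz inequality shows that $E_r=\{X\ge1\}$ is suitable.
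\end{proof}

\subsection{Covering the geodesic by gates}

In the rest of the paper, for $\vp>0$ we set
$$
n=\log(1/\vp),\qquad K=\vp\ell,\qquad R=n^2K^{a-2},
$$
and a face is large if its size is at least $K$. An event holds \emph{with high probability} if its probability tends to one as $\ell\to\infty$ and then $\vp\to0$. The \emph{basic intervals} are the $[iR,(i+1)R]$, for $i\ge0$.

\begin{proposition}\label{p:cover}
Under $\P^{(p)}_l$, the following holds with high probability.
\begin{enumerate}
\item[(i)] Each stretch of $\gamma$ has length at most $R$. Each basic interval meets at most $n^3$ stretches and carries at most $CR$ faces of $\gamma$.
\item[(ii)] The geodesic $\gamma$ contains non-overlapping gates, with large ends and lengths at most $(\sqrt\vp\ell)^{a-2}$, whose complement is covered by at most $e^{-n^{1/3}}\ell^{a-2}/R$ basic intervals.
\end{enumerate}
\end{proposition}

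\begin{proof}
By Lemma \ref{l:tight}(ii), it is enough to work, for a fixed $M'$, on the event that $H(\square)\le M'\ell^{a-2}$ and that $P$ stays in $[\ell/M',M'\ell]$. There are then at most $e^{Cn}$ basic intervals to consider. By Lemma \ref{l:spine}, large faces appear on $\gamma$ at a rate between $cn^2/R$ and $Cn^2/R$, and faces appear at a bounded rate. Poisson tail bounds and a union bound give (i).

Let $b=\lceil e^{\sqrt n}\rceil$ and $\rho_j=b^jR$. Let $J$ be the largest even integer with $\rho_J\le(\sqrt\vp\ell)^{a-2}$, so that $J\asymp\sqrt n$. The intervals of level $j$ are the $[i\rho_j,(i+1)\rho_j]$. For $j<J$, such an interval is \emph{successful} if the map filling the target hole at its initial time satisfies $E_r$, with $r=\lfloor\rho_j^{1/(a-2)}\rfloor\ge K$. We also declare it successful if, at that time, the target has been discovered or $P\notin[\ell/M',M'\ell]$.

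By Lemmas \ref{l:spine} and \ref{l:window}, each interval is successful with conditional probability at least $c$ given the earlier ones of the same level. So an interval of level $j+1$ contains fewer than $cb/2$ successful intervals of level $j$ with probability at most $e^{-c'b}$. By a union bound, with high probability this happens for no interval. No independence between the levels is needed.

The rest is deterministic. First retain the intervals of level $J$ contained in $[0,H(\square)]$. Given a retained interval of level $j+1$, choose one gate in each of its successful subintervals of level $j$. Then retain its subintervals of level $j-1$ whose interiors miss these gates, and set aside those which are only partly covered.

Each round multiplies the retained length by at most $1-c$, and sets aside at most a fraction $2/b$ of it. After $J/2$ rounds, the complement of the chosen gates is covered by basic intervals of total length at most
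$$
\rho_J+M'\ell^{a-2}\big((1-c)^{J/2}+J/b\big).
$$
This is less than $e^{-n^{1/3}}\ell^{a-2}$ for $\vp$ small.
\end{proof}

\begin{corollary}\label{c:ratio}
Under $\P^{(p)}_l$, we have $\ell^{2-a}\big(\dg(f_r,\square)-\mu\,d(f_r,\square)\big)\to0$ in probability, uniformly in $p,l\in[\ell/M,M\ell]$.
\end{corollary}

\begin{proof}
Let $X=\ell^{2-a}\dg(f_r,\square)$ and $Y=\mu\ell^{2-a}d(f_r,\square)$. Replace each gate by a shortest path for $\dg$, and follow $\gamma$ elsewhere. By Proposition \ref{p:cover}, $X\le(1+2\kappa)Y+Ce^{-n^{1/3}}$ with high probability. Since $Y$ is tight and $\kappa$ is arbitrary, $(X-Y)_+\to0$ in probability.

By Lemmas \ref{l:tight} and \ref{l:layers}, $X=\mu\ell^{2-a}\sum_{i<\tau}1/(2P(i))+o(1)$ for the peeling by layers. The same formula holds for $Y$ and the uniform exploration. Indeed, given the perimeters, $d(f_r,\square)$ is a sum of independent exponential variables with means $1/(2P(i))$, and its variance is $O(\ell^{a-3})$. The two perimeter chains have the same law, so $\E[\arctan X-\arctan Y]\to0$. Together with $(X-Y)_+\to0$ and the tightness of $Y$, this forces $X-Y\to0$.
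\end{proof}

\section{Scaling limit in the dilute case}\label{s:dilute}

We return to $\P^{(\ell)}$, and keep the notation $n,K,R$.

\subsection{Large faces are dense}

For a face $x$, let $\pi(x)$ be the first large face on the geodesic from $x$ to $f_r$, with $\pi(x)=x$ if $x$ is large.

\begin{lemma}\label{l:net}
With high probability, for every face $x$, the geodesic from $x$ to $\pi(x)$ has length at most $R$ and at most $R$ edges.
\end{lemma}

\begin{proof}
Work first under $\P^{(k)}_\ell$, with $k<K$. By Lemma \ref{l:tight}(i) and $a>2$, the time spent by $P$ below $k$ has mean at most $Ck^{a-2}$, from any starting point. By the Markov property, it exceeds $sk^{a-2}/2$ with probability at most $Ce^{-cs}$. Now apply Lemma \ref{l:spine}. For $s\ge1$, outside an event of probability $Ce^{-cs}$, the geodesic reaches a face of size at least $2k$, possibly the target, within length $sk^{a-2}$ and within $Csk^{a-2}$ edges.

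Take $s=C\log(\ell/k)$, so that this probability is at most $(k/\ell)^{a+1}$. By \eqref{eq:reroot}, under $\P^{(\ell)}$ the expected number of faces of size less than $K$ for which this fails is at most
$$
\sum_{k<K}m_\ell(k)(k/\ell)^{a+1}\le C\ell^{-3/2}\sum_{k<K}\nu(k-1)k^{a+1/2}\le C\vp^{3/2}.
$$
If there is no such face, we iterate from $x$, the size at least doubling each time. The length and the number of edges up to $\pi(x)$ are then at most $C\sum_{j\ge0}(2^{-j}K)^{a-2}(n+j)\le CnK^{a-2}\le R$.
\end{proof}

\subsection{Balls with frozen large faces}

A ball of radius $2R$ may contain many large faces, for instance when it contains a macroscopic one. This is no longer so if paths are stopped at large faces.

\begin{lemma}\label{l:frozen}
With high probability, the following holds for every large face $u\ne f_r$ and every edge $e$ of $u$. At most $n^C$ large faces can be reached from $u$ by a path of length at most $2R$ which starts through $e$ and has no large inner face.
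\end{lemma}

\begin{proof}
Let $L=\lceil(2R)^{1/(a-2)}\rceil$, so that $K\le L\le\min(n^CK,\ell)$. Under $\Q^{(k)}_\ell$, start with one active arc of at most $L$ edges. Declare the edges of a new face active if its size is less than $L$, and frozen otherwise. If $e$ is in the initial arc, the faces in the statement, other than $u$, are discovered by time $L^{a-2}$. Let $X$ be the number of large faces discovered so far, and let $\beta=(K/L)^{2a}$. We will show that at time $L^{a-2}$,
\begin{equation}\label{eq:tail}
\Q^{(k)}_\ell(X\ge m)\le Ce^{-c\beta m}.
\end{equation}
A face of size $k\ge K$ is covered by at most $3k/K$ such arcs. By \eqref{eq:first}, the probability that $X\ge m$ for some large face and some arc is then at most $C\vp^{-a}e^{-c\beta m}$. The choice $m=n^2/\beta$ proves the lemma.

\emph{The Lyapunov function.} We ignore the holes without active edges. Consider a hole with $2p$ edges, of which $\alpha\ge1$ are active. For an active edge $e$, let $\lambda_e\in[1,2p]$ be the clockwise distance to the next active edge. Put $N=\sum_e\min(\lambda_e,L)$, so that $\alpha\le N\le2p$.

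Let $\f=h^\uparrow/\w$. This function is increasing and $\f(p)\asymp p^{a+1/2}$. As in \cite{BBCK18}, the harmonicity of $h^\uparrow$ shows that a step in a free hole preserves the sum of $\f$ over the holes on average. Give our hole the value
$$
v=1+\frac NL\quad\text{if it is the target hole},\qquad v=\min\Big(1+\frac NL,\ \frac{\f(p)}{\f(L)}\Big)\quad\text{if it is free}.
$$
Let $V=\beta X+\sum_{\text{holes}}v$; initially $V\le3$. For each hole, we will bound the increments of $V$ from above by numbers $\xi\le C$ such that
\begin{equation}\label{eq:xi}
\sum\text{rate}\cdot\xi\le CvL^{2-a}\qquad\text{and}\qquad\sum\text{rate}\cdot\xi^2\le CvL^{2-a}.
\end{equation}
Then, for $\vartheta\le1$, the drift of $e^{\vartheta V}$ is at most $C_1\vartheta L^{2-a}Ve^{\vartheta V}$. So $\exp(e^{-C_1tL^{2-a}}V_t)$ is a supermartingale, and \eqref{eq:tail} follows.

\emph{Case 1: $v=1+N/L$.} In a free hole we describe each gluing by its shorter arc, so that the rates of $j$-discoveries and of removals of $2j$ edges are at most $C\nu(j)$ and $C\nu(-j)$ per active edge. A $j$-discovery increases $N$ by at most $2\min(j,L)$.

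Suppose that an arc $J$ of $2j$ edges is removed. Let $N'$ and $N''$ correspond to the remaining hole and to the new one. Then $N'\le N$ and $N'+N''\le N+2L$. So the sum of the values increases by at most $\min(\f(j)/\f(L),3)\le C\min(j/L,1)$.

Call an active edge \emph{exposed} if the next or the previous active edge is at distance more than $L$. There are at most $2N/L$ exposed edges. If $J$ contains none, then $N'\le N-2j$, because the $\lambda_e$ which are merged are not truncated. For a given $j$, at most $CjN/L$ arcs $J$ contain an exposed edge.

Let $j_*=\min(L,p)/4$. For $j>j_*$ take $\xi=C\min(j/L,1)$. For $j\le j_*$, take $\xi=2j/L$ for a discovery, and for a removal take
$$
\xi=\frac{\f(j)}{\f(L)}-\frac{2j}L{\bf 1}_{J\text{ has no exposed edge}}.
$$
By \eqref{eq:nu} and \eqref{eq:reg}, the terms $\pm2j/L$ compensate up to $C\alpha j_*^{2-a}/L$, and the terms with $j>j_*$ obey the same bound. This is at most $CvL^{2-a}$: use $\alpha\le N$ if $p\ge L$, and $\alpha\le2p$ if $p<L$. The arcs with an exposed edge add at most $C\sum_{j\le L}(jN/L)j^{-a}(j/L)\le CNL^{1-a}$. The terms $\f(j)/\f(L)$ add at most $C\alpha L^{1-a}$, which also bounds the second sum in \eqref{eq:xi}.

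The target is discovered at rate at most $C\ell^{2-a}\le CL^{2-a}$, and this increases $V$ by at most $3$. Finally, $X$ increases otherwise at rate at most $CNK^{1-a}\le CvL^{2-a}/\beta$, so we may add $\beta$ to the corresponding $\xi$.

\emph{Case 2: $v=\f(p)/\f(L)<1+N/L$.} Then $p\le CL$. Let $\xi$ be the increment of $\sum\f/\f(L)$, truncated from above at a large constant. It has non-positive mean. For the gluings, and for the $j$-discoveries with $j\le p/2$, \eqref{eq:reg} gives $|\xi|\le Cvj/p$. They contribute at most $Cv^2p^{2-a}\le CvL^{2-a}$ to the second sum in \eqref{eq:xi}. The other discoveries contribute at most
$$
Cp\sum_{j>p/2}\nu(j)(p/j)^a\min(j/L,1)^{2a+1}\le C(p/L)^{a+1}L^{2-a}\le CvL^{2-a}.
$$
Finally, $X$ increases at rate at most $Cp^{1+a}K^{1-2a}\le CvL^{2-a}/\beta$. This proves \eqref{eq:xi}.
\end{proof}

\subsection{From two to three distinguished faces}

Section \ref{s:gates} concerns maps with two distinguished faces. Under $\P^{(\ell)}$, besides the ends of a geodesic, there is a third face whose size is exactly $\ell$. The next lemma removes this constraint.

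\begin{lemma}\label{l:transfer}
For $\ell$ large, a map $\m$ of law $\P^{(\ell)}$ can be realized as the content of a hole, at some time of the uniform exploration of a larger map $\widehat\m$, in such a way that the following holds for each fixed $M$. Let $\mathcal B$ be a property of a map with edge lengths and two distinguished faces, not depending on the root edge. Suppose that $\P^{(p)}_l(\mathcal B)\le\beta$ for all $p,l\in[\ell/M,M\ell]$. Then the probability that $(\widehat\m,u,v)$ satisfies $\mathcal B$ for some faces $u\ne v$ with sizes in $[\ell/M,M\ell]$ is at most $C\sqrt\beta$.
\end{lemma}

\begin{proof}
Choose $s>0$ such that $|S|$ stays below $\ell/8$ during $N=\lfloor s\ell^{a-1}\rfloor$ steps with probability at least $3/4$. The walk visits $x$ by time $N$ with probability at least
$$
\sum_{i\le N}\P(S_i=x)\Big/\sum_{i\le N}\P(S_i=0).
$$
The walk is aperiodic and $a-1>1$. So, by Gnedenko's local limit theorem, the numerator is equivalent to $\ell^{a-2}\int_0^s\varphi_t(x/\ell)dt$, where the $\varphi_t$ are the stable densities, and this integral is continuous and positive at $0$. Hence the ratio is at least $3/4$ for $|x|\le\delta\ell$, for some $\delta\in(0,1/8)$.

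Inside $[3\ell/4,5\ell/4]$, a path has the same probability for a cell as for the $\nu$-walk, up to a bounded ratio of values of $\w$. Therefore, for $k\in\mathcal I=[(1-\delta)\ell,\ell]$, the first cell under $\P^{(k)}$ visits $\ell$ with probability at least $c$.

Let $\mathbf N$ give each rooted map the mass $\prod_fq_{|f|}/(2\,\#\mathrm{Edges})$, the product being over all the faces. Marking a face of size $k$ turns $\mathbf N$ into $\frac{q_kW^{(k)}}{2k}\P^{(k)}$. These masses add up to at least $c\ell^{-2a}$ over $k\in\mathcal I$. Let $\widehat\P$ be the normalized sum of these measures, and let $X$ be the number of faces with size in $\mathcal I$. For events not depending on the root, $\widehat\P$ has density at most $C\ell^{2a}X$ with respect to $\mathbf N$. By \eqref{eq:count}, $X$ has bounded mean under $\widehat\P$.

Marking two faces of sizes $p$ and $l$ turns $\mathbf N$ into $\frac{c_{\bf q}^2}{4p}\nu(p-1)\nu(l-1)h_l(p)\,\P^{(p)}_l$. These masses add up to at most $C\ell^{-2a}$ over $p,l\in[\ell/M,M\ell]$. Splitting according to whether $X>\beta^{-1/2}$, we see that the event of the statement has $\widehat\P$-probability at most $C\sqrt\beta$.

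Let $\widehat\m$ have law $\widehat\P$, conditioned on the event that its first cell visits $\ell$. This event has probability at least $c$. The content $\m$ of the hole at the first visit has law $\P^{(\ell)}$.
\end{proof}

The dual of $\m$ is obtained from that of $\widehat\m$ by contracting everything outside the hole to $f_r$. We mark with a hat the objects related to $\widehat\m$. For faces $u,v\ne f_r$ of $\m$,
\begin{equation}\label{eq:contract}
d(u,v)=\min\big(\widehat d(u,v),\ d(u,f_r)+d(f_r,v)\big),
\end{equation}
and the same holds for $\dg$. A geodesic of $\m$ which avoids $f_r$ is a geodesic of $\widehat\m$. Since the whole boundary of the hole is at the same height in $\widehat\m$, the geodesic from a face to $f_r$ is the initial part of its geodesic to $\widehat f_r$.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{p:approx} when $a>2$]
Let $u=f_i$ and $v=f_j$. By Proposition \ref{p:Lambda}, we may assume that their sizes lie in $[\ell/M,M\ell]$. Let $\gamma$ be the geodesic from $u$ to $v$ in $\m$. If it contains $f_r$, the chain $u,f_r,v$ is optimal. Otherwise, $\gamma$ is also their geodesic in $\widehat\m$. By Lemma \ref{l:transfer}, the conclusions of Proposition \ref{p:cover} hold with high probability for $\widehat\m$, with root face $u$ and target $v$. We also assume the conclusions of Lemmas \ref{l:net} and \ref{l:frozen} for $\m$.

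Let $\gamma([0,\sigma])$ be the common part of $\gamma$ and of the geodesic from $u$ to $\widehat f_r$. A stretch contained in $\gamma([0,\sigma])$ is good. So is a stretch contained in a gate which starts after $\sigma$. Indeed, the definition of a gate then applies with $y=\widehat f_r$. The geodesic from an inner face of the stretch to $\widehat f_r$ thus contains an end of the gate, and by uniqueness it follows $\gamma$ up to this end.

The ends of the gates are large. So every other stretch meets $[\sigma,\sigma+(\sqrt\vp\ell)^{a-2}]$ or one of the basic intervals of Proposition \ref{p:cover}(ii). For $\vp$ small, at most $2n^3e^{-n^{1/3}}\ell^{a-2}/R$ stretches are therefore not good.

Let $x_0,\dots,x_m$ be such a stretch. The sequence $\pi(x_0),\dots,\pi(x_m)$ goes from $x_0$ to $x_m$. By \eqref{eq:updown}, distinct consecutive terms satisfy $\Lambda_\m\le3R$. Each term is reached from $x_0$, through the first edge of the stretch, by a path of length at most $2R$ with no large inner face. By Lemma \ref{l:frozen}, the sequence takes at most $n^C$ values. Erasing its loops gives a chain of large faces of total $\Lambda_\m$-length at most $3Rn^C$.

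Using \eqref{eq:good} on the good stretches, we obtain a chain of large faces from $u$ to $v$ of length at most
$$
d(u,v)+6n^{C+3}e^{-n^{1/3}}\ell^{a-2}.
$$
It remains to let $\vp\to0$.
\end{proof}

The proof of Theorem \ref{th:fpp} is now complete.

\begin{proof}[Proof of Theorem \ref{th:GH} and Corollary \ref{cor:tree}]
Fix $M$, and consider the faces with size in $[\ell/M,M\ell]$. By Corollary \ref{c:ratio} and \eqref{eq:reroot}, we have $\dg(f_r,u)-\mu\,d(f_r,u)=o(\ell^{a-2})$ in probability, simultaneously for all such $u$. By Corollary \ref{c:ratio} and Lemma \ref{l:transfer}, the same holds for the distances in $\widehat\m$ between two such faces. By \eqref{eq:contract}, it holds for their distances in $\m$. The maximal size divided by $\ell$ is tight, so for fixed $\vp$ it holds for all pairs of large faces.

By Lemma \ref{l:net}, with high probability every face is within $R=n^2\vp^{a-2}\ell^{a-2}$ of a large face, for $d$, for $\dg$ and for the tree distance. Letting $\vp\to0$ proves \eqref{eq:prop}.

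Since the number of large faces is tight, we also get the following. For each $\delta>0$ there is $N$ such that, for large $\ell$, with probability at least $1-\delta$, every face is within $\delta\ell^{a-2}$ of $\{f_1,\dots,f_N\}$ for the three distances. By Theorem \ref{th:fpp} and the portmanteau theorem, $\{\omega_1,\dots,\omega_N\}$ is then a $\delta$-net of $\mathcal D$ with probability at least $1-\delta$. So $\mathcal D$ is a.s.\ totally bounded. The convergence of these finite nets gives the Gromov--Hausdorff convergence for $\df$, and \eqref{eq:prop} extends it jointly to $\dg$. The same argument, with Theorem 1.5 of \cite{Kam24} in place of Theorem \ref{th:fpp}, proves Corollary \ref{cor:tree}.
\end{proof}

\end{document}
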